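# Gaussian Fluctuations of Riesz Diffusions in the Full Potential Range

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove a functional central limit theorem for Brownian particles on $\mathbb T^d$ with the repulsive mean-field interaction $|x|^{-s}$, for every $d\ge1$ and every $0<s<d$. This includes the Coulomb gas in all dimensions $d\geq 3$. The interaction is not regularized, the initial positions are independent, and the empirical measure is centered at its expectation. The limit solves the linearized Dean-Kawasaki equation, and the weak error is polynomially small. The main step is a regularity estimate for the Kolmogorov equation of the particle system that is uniform in the number of particles.

**Keywords:** mean-field systems, Riesz and Coulomb gases, central limit theorem, Kolmogorov equation, weak error rate.

**A.M.S. subject classification:** 60F17, 60H15, 60K35

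## 1 Introduction

This paper studies the fluctuations of the singular particle system

$$dX_t^i=-\frac1N\sum_{j\ne i}\nabla g(X^i_t-X^j_t)\,dt+\sqrt2\,dW^i_t,\qquad 1\le i\le N,\tag{1.1}$$

on $\mathbb T^d$. Its empirical measure $\mu^N_t=N^{-1}\sum_i\delta_{X^i_t}$ approximates the solution of

$$\partial_t\rho=\Delta\rho+\nabla\cdot(\rho\,\nabla g*\rho).\tag{1.2}$$

**Assumption 1.1.** *Let $0<s<d$. The potential $g$ is even and smooth away from $0$, and $g-|x|^{-s}$ is smooth near $0$. The probability density $\rho$ is a smooth solution of (1.2) on $[0,T]\times\mathbb T^d$. The $X_0^i$ are independent with law $\rho_0$, and independent of the Brownian motions.*

The periodic Riesz kernels have this form. Fluctuating hydrodynamics predicts that

$$Z^N_t:=\sqrt N\,(\mu^N_t-\mathbf E\mu^N_t)$$

converges to the solution of the linearized Dean-Kawasaki equation

$$\partial_tZ=\Delta Z+\nabla\cdot(Z\,\nabla g*\rho+\rho\,\nabla g*Z)-\nabla\cdot(\sqrt{2\rho}\,\xi).\tag{1.3}$$

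Here $\xi$ is a vector-valued space-time white noise, and $Z_0$ is an independent centered Gaussian field with $\mathbf EZ_0(\varphi)^2=\operatorname{Var}_{\rho_0}(\varphi)$.

### 1.1 Main Results

We confirm the prediction under Assumption 1.1. The process $Z^N$ converges in law to $Z$, and there is $\delta=\delta(d,s)>0$ such that

$$|\mathbf E\mathcal F(Z^N)-\mathbf E\mathcal F(Z)|\lesssim N^{-\delta}$$

for smooth cylindrical functionals $\mathcal F$. The precise statement is Theorem 4.5. Along the way we obtain a law of large numbers in the supremum norm, at scales arbitrarily close in exponent to the interparticle distance $N^{-1/d}$ (Lemmas 2.3 and 2.5).

We do not compute $\mathbf E\mu_t^N$ to precision $N^{-1/2}$. A heuristic in Section 1.3 indicates that it cannot be replaced by $\rho_t$ when $s\geq 2d/3$.

### 1.2 Literature Review and Notations

For regular interactions the central limit theorem is classical [TH81, FM97]. Singular mean-field limits were obtained by relative entropy [JW18], modulated energy [Ser20] and their combination [BJW19]. We refer to [Ros26, NS26] for recent developments.

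The closest results on fluctuations are those of Wang, Zhao and Zhu [WZZ23], who allow forces of size $|x|^{-1}$, and of Cecchin and Nikolaev [CN25], who obtain rates for vortices and for Coulomb interactions in low dimension. Regularized Riesz potentials are treated in [CHJ24], and results based on commutator estimates have been announced by Huang, Rosenzweig and Serfaty.

Entropy and energy methods bound the nonlinear term of the fluctuation equation in absolute value. The sharp modulated-energy error is $N^{s/d-1}$ [CRS23, HRS25], which lies below the fluctuation scale only for $s<d/2$. A similar obstruction restricts the lattice results [JM18, LS26] to $d\le3$. To our knowledge, no earlier central limit theorem covers the whole range $s<d$, or the Coulomb dynamics in every dimension. We bound the *fluctuation* of the nonlinear term and leave its mean in the centering, as is done for hard spheres in [BGSS23].

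Our starting point is the method of Djurdjevac, Ji and Perkowski [DJP25] for smooth interactions; see also [GK24]. They test the dynamics against a solution of a backward Kolmogorov equation, so that the drift cancels and only quadratic variations have to be compared. This requires spatial regularity of the derivative in the measure, which they derive by decoupling one particle from the flow and using parabolic smoothing. We apply this scheme to the Kolmogorov equation of the $N$-particle system itself.

Two further ideas are borrowed. The functional in Lemma 2.2 is a particle version of the interaction Morawetz functional [CKSTT04]. The transfer of regularity from a limiting equation to small scales in Chapter 3 follows the principle of Avellaneda and Lin [AL87].

#### 1.2.1 Notation

We write $x_{ij}=x_i-x_j$, and $p_t$ is the kernel of $e^{t\Delta}$ on $\mathbb T^d$. Fix $\alpha\in(1,2)$ and $0<\beta<\min(s,\alpha-1)$ with

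$$s+2-\alpha+\beta<d.$$

We then take $\kappa>0$ small, and finally $\eta>0$ small depending on $\kappa$. The scales are

$$r=N^{-1/s},\qquad \ell=(rN^{-1/d})^{1/2},\qquad a=N^{-(1-\eta)/d},\qquad \tau=N^{-\kappa}\ell^2.$$

The letter $c$ denotes positive exponents that do not depend on $\kappa$ or $\eta$. Since $s<d$, we have $r/\ell\le N^{-c}$ and $\ell/a\le N^{-c}$. Constants in $\lesssim$ do not depend on $N$. The symbols $\lesssim_*$ and $O_*$ allow an additional factor $N^{C\eta}$ with $C=C(d,s)$. Throughout, $N$ is large.

A quantity is *negligible* if it is $O(N^{-q})$ for all $q$, uniformly in the starting points and times under consideration. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. For example, a continuous martingale with bracket at most $v$ has increments at most $N^\epsilon\sqrt v$ w.o.p., for each fixed $\epsilon>0$.

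Finally, set

$$[f]_{\alpha,\ell}=\sup_{x,h}\frac{|f(x+h)+f(x-h)-2f(x)|}{(|h|+\ell)^\alpha},\qquad [f]_\alpha=[f]_{\alpha,0}.$$

The seminorm $[f]_\alpha$ is equivalent to the $(\alpha-1)$-Hölder seminorm of $\nabla f$. For $\ell'\in\{0,\ell\}$,

$$[e^{t\Delta}f]_{\alpha,\ell'}\lesssim(t+\ell'^2)^{-\alpha/2}\|f\|_\infty,\qquad\|\nabla^2e^{t\Delta}f\|_\infty\lesssim t^{-1}\|f\|_\infty.\tag{1.4}$$

Hessians carry the operator norm, and these constants do not depend on the number of variables.

### 1.3 Formal Derivation

Two particles interact with energy of order one at distance $r$. For $s>d/2$, the Boltzmann factor $e^{-g/N}$ suggests a correction to (1.2) of size

$$N\int\big(e^{-g/N}-1+g/N\big)\asymp N^{1-d/s}.$$

This is at least $N^{-1/2}$ when $s\ge2d/3$. The computation motivates the centering and is not used below.

Fix $\bar t\le T$ and a test function $\varphi$. Let $\varphi_t$ solve the adjoint of the linearized equation (see Lemma A.2),

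$$\partial_t\varphi_t+\Delta\varphi_t+\mathcal K_t\varphi_t=0,\qquad\varphi_{\bar t}=\varphi,\tag{1.5}$$

where

$$\mathcal K_t\varphi(x)=-\int\nabla g(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\rho_t(y)\,dy.$$

The solution of (1.3) is then given by

$$Z_{\bar t}(\varphi)=Z_0(\varphi_0)+\int_0^{\bar t}\!\!\int\sqrt{2\rho_t}\,\nabla\varphi_t\cdot\xi(dt,dx).\tag{1.6}$$

On the particle side, let $u(t,X)=\mathbf E[\sum_i\varphi(X^i_{\bar t})\mid X_t=X]$. This function solves the Kolmogorov equation, so Itô's formula gives

$$\sqrt N\,Z^N_{\bar t}(\varphi)=u(0,X_0)-\mathbf Eu(0,X_0)+\sqrt2\sum_i\int_0^{\bar t}\nabla_iu(t,X_t)\cdot dW^i_t.\tag{1.7}$$

The task is therefore to show that $\nabla_iu\approx\nabla\varphi_t(x_i)$.

The force between particles $i$ and $j$ acts on $u$ through $(\nabla_i-\nabla_j)u$, which vanishes at $x_i=x_j$ by symmetry. A bound on $[u]_\alpha$ in each variable thus reduces the singularity $|x|^{-s-1}$ to the integrable $|x|^{\alpha-2-s}$. This makes the interaction of one particle a perturbation of its Laplacian at scales above $r$. At scale $r$ the interaction is strong, but it involves few particles.

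In Chapter 2 we prove a priori estimates for a truncated system and then remove the truncation. Chapter 3 treats systems with few particles. Chapter 4 contains the regularity estimate for $u$ and the main theorem. Two analytic facts are collected in Appendix A.

## 2 A Priori Estimates

### 2.1 Estimates for the Truncated Systems

Let $t_0=r^2$ and

$$\lambda(t)=N^{-C_*\eta}\Big(\frac{t\wedge t_0+N^{-C_0}}{N}\Big)^{1/(s+2)}.$$

The constants $C_*>0$ and $C_0\geq 2/s$ depend only on $d,s$ and are fixed in Lemma 2.5. Let $\zeta$ be a smooth radial function with values in $[0,1]$, equal to $0$ for $|x|\le\frac12$ and to $1$ for $|x|\ge1$. Set

$$F_t(x)=-N^{-1}\nabla g(x)\,\zeta(x/\lambda(t)).$$

For $M\le N$, the *$M$-system* is the diffusion on $(\mathbb T^d)^M$ with generator

$$\mathcal L_t=\sum_i\Delta_i+\sum_{i<j}F_t(x_{ij})\cdot(\nabla_i-\nabla_j).$$

Its drift is $b_i=\sum_jF_t(x_{ij})$. With $e(t)=N^{-1}\lambda(t)^{-s}\geq1$ and $f(t)=e(t)/\lambda(t)$, we have

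$$|F_t(x)|\lesssim\frac{1}{N(|x|+\lambda(t))^{s+1}},\qquad\int_0^{t_0}e\lesssim_*r^2,\qquad\int_0^{t_0}f\lesssim_*r.\tag{2.1}$$

For $t\ge t_0$ the force does not depend on time, and $e(t)\lesssim_*1$.

For a configuration $X$ of any size put $\mu_X=N^{-1}\sum_i\delta_{x_i}$ and $m_X=p_{a^2}*\mu_X$. We call $X$ *spread* if $\|m_X\|_\infty\le K$. The constant $K$ is arbitrary but fixed, and implicit constants may depend on it. A spread configuration has $O(N^\eta)$ particles in each ball of radius $O(a)$. Hence, for $0<q<d$, $\theta>0$ and $z\in\mathbb T^d$,

$$\frac1N\sum_l(|z-x_l|+\theta)^{-q}\lesssim1+N^{\eta-1}\theta^{-q},\qquad\sum_l|F_t(z-x_l)||z-x_l|\lesssim_*e(t).\tag{2.2}$$

A *cluster* is a connected component of the graph that joins particles at distance at most $\ell$. Since $N^\eta\ell\ll a$, each cluster of a spread configuration has $O(N^\eta)$ particles and diameter $O(N^\eta\ell)$.

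**Lemma 2.1.** *Start an $M$-system at any time from a spread configuration. W.o.p., for a time $\tau$, every particle stays in its connected component of the $\ell/10$-neighborhood of that configuration.*

**Proof.** Stop the system when the conclusion first fails. Until then each particle has moved by $O(N^\eta\ell)$, so the configuration is still spread.

Take a point $z$ of an $\ell/100$-net at distance at least $\ell/20$ from the initial configuration. Let $\phi\ge0$ be a bump function of scale $\ell$, supported in $B(z,\ell/20)$ and equal to one on $B(z,\ell/50)$. The process $\sum_i\phi(X^i_t)$ starts from zero. By (2.2), its drift is $O_*(e(t)\ell^{-2})$ and its bracket grows at rate $O_*(\ell^{-2})$. It is therefore $O_*(N^{-\kappa/2})<1$ w.o.p. A particle leaving the neighborhood would make one of these polynomially many processes at least one. □

For $r\le L\le2a$ and $z\in\mathbb T^d$, let $\chi$ be a cutoff with values in $[0,1]$, equal to one on $B(z,L)$, supported in $B(z,2L)$, and with $|\nabla^k\chi|\lesssim L^{-k}$. Write $\chi_i=\chi(x_i)$ and define

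$$\Psi_z(X)=\sum_{i<j}\psi(x_i,x_j),\qquad\psi(x,y)=\chi(x)^2\chi(y)^2\sqrt{|x-y|^2+\lambda(0)^2/4}.$$

**Lemma 2.2. (Morawetz estimate)** *Let $\sigma=s/(s+1)$.*

*(i) Let $X$ be spread, with $\sum_l|F_t(x_{il})||x_{il}|\le\bar e$ for all $i$, where $\bar e\ge1$. Then $0\le\Psi_z\lesssim_*L$, $|\nabla_i\Psi_z|\lesssim_*\chi_i$, $\Delta\Psi_z\ge-O_*(1/L)$, and*

$$\sum_ib_i\cdot\nabla_i\Psi_z\ge\sum_{i<j}\chi_i^2\chi_j^2|F_t(x_{ij})|-O_*(\bar e/L).\tag{2.3}$$

*(ii) Let $J$ be a time interval of length $L^2$. W.o.p., up to the first time the system ceases to be spread,*

$$\int_J\sum_{x_i,x_j\in B(z,L)}|F_t(x_{ij})||x_{ij}|\,dt\lesssim_*L^2(r/L)^\sigma.\tag{2.4}$$

*(iii) If $M\lesssim N^\eta$, then (2.4) holds in expectation with the sum taken over all pairs, from any initial configuration.*

**Proof.** The first three bounds follow from $\psi\lesssim L$, $|\nabla_x\psi|\lesssim\chi(x)$ and $\nabla_x^2\psi\ge-C/L$.

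Up to a term $O(1/N)$, whose contribution to (2.3) is $O_*(1)$, the force $F_t(x)$ is a nonnegative multiple of $x$ supported in $|x|<1/4$. For this part of the force, the lower bound on $\nabla_x^2\psi$ gives

$$F_t(x_{ij})\cdot\big(\nabla_x\psi(x_i,x_k)-\nabla_x\psi(x_j,x_k)\big)\ge-C|F_t(x_{ij})||x_{ij}|/L.$$

Since $|x_{ij}|\ge\lambda(0)/2$ on the support of $F_t$, we also have

$$F_t(x_{ij})\cdot(\nabla_x-\nabla_y)\psi(x_i,x_j)\ge\chi_i^2\chi_j^2|F_t(x_{ij})|-C|F_t(x_{ij})||x_{ij}|/L.$$

Only terms with $x_k$ and at least one of $x_i,x_j$ in $B(z,2L)$ contribute. Summing them proves (2.3).

For (ii), apply Itô's formula to $\Psi_z$. The martingale has bracket $O_*(L^2)$, and $\int_Je\lesssim_*L^2$. Hence, w.o.p.,

$$\int_J\sum_{x_i,x_j\in B(z,L)}|F_t(x_{ij})|\,dt\lesssim_*L.$$

Now use $|F_t(x)||x|\le L'|F_t(x)|+C(r/L')^s$ with $L'=L(r/L)^\sigma$.

In (iii) every configuration is spread. Take expectations in Itô's formula for $\sum_z\Psi_z$, where $z$ runs over an $L/2$-net with bounded overlap. At each time only $O(M)$ terms are nonzero, so the same computation applies. Pairs at distance more than $L/2$ satisfy $|F_t(x)||x|\lesssim(r/L)^s$. □

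We measure the distance to the mean-field solution by

$$\mathfrak d(t,X)=\|m_X-\rho_t\|_\infty.$$

**Lemma 2.3. (Local law)** *There is a constant $C_1$ with the following property. Let $N^{-\eta/3}\le\varepsilon\le N^{-\eta/6}$, and start an $M$-system at time $t'$ with $\mathfrak d(t',X_{t'})\le\varepsilon$. Then w.o.p. $\mathfrak d(t,X_t)\le C_1\varepsilon$ for all $t\in[t',T]$.*

**Proof.** Stop when $\mathfrak d$ reaches one, so that the configuration is spread. Fix $(t,z)$. At time $v\le t$, test both $\mu=\mu_{X_v}$ and $\rho_v$ against $\phi=p_\theta(z-\cdot)$, where $\theta=t-v+a^2$. The Laplacians cancel the time derivative of $\phi$. We use repeatedly that $|\nabla^kp_\theta|\lesssim\theta^{-k/2}p_{2\theta}$, and that $p_{2\theta}(\cdot+h)\lesssim p_{4\theta}$ for $|h|\lesssim a$.

The martingale has bracket $O(N^{-1}a^{-d})=O(N^{-\eta})$, so it is at most $N^{-\eta/3}$ w.o.p. The interaction term is

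$$\frac12\iint NF_v(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))\,\mu(dx)\mu(dy).$$

Put $L_0=a^{1/4}$ and $G=-\zeta(\cdot/L_0)\nabla g$. The difference $NF_v-G$ is supported in $|x|\le L_0$ and bounded by $N|F_v|$.

*Short distances.* For pairs at distance at most $a$, apply (2.4) with $L=2a$ on a covering by space-time cells. Their contribution, integrated in time, is $O(N^{-c}\int\theta^{-1}dv)$. For pairs at distance between $a$ and $L_0$, write $\nabla\phi(x)-\nabla\phi(y)$ as an integral of $\nabla^2\phi$ and compare $\mu$ with Lebesgue measure on cells of side $a$. This gives $O(L_0^{d-s}/\theta)$. The same bound holds for the part $-\nabla g-G$ in the equation for $\rho$.

*Long distances.* The remaining term is $\int\nabla\phi\cdot(G*\mu)\,d\mu$. By (2.2), $\|G*\mu\|_{C^1}\lesssim L_0^{-2}$. Replacing both copies of $\mu$ by $m=m_{X_v}$ therefore costs $O(aL_0^{-2}/\theta)$. Next,

$$\|\nabla\phi(\cdot+h)-\nabla\phi\|_{L^1}\lesssim|h|^{\alpha-1}\theta^{-\alpha/2},$$

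and $|h|^{\alpha-2-s}$ is integrable. In the symmetrized form, replacing $m\otimes m$ by $\rho_v\otimes\rho_v$ thus costs $O(\theta^{-\alpha/2}\mathfrak d(v,X_v))$.

Since $\int\theta^{-1}dv\lesssim\log N$ and $\|p_{a^2}*\rho-\rho\|_\infty\lesssim a^2$, we obtain

$$\mathfrak d(t,X_t)\lesssim\varepsilon+\int_{t'}^t(t-v)^{-\alpha/2}\,\mathfrak d(v,X_v)\,dv.$$

Uniformity in $(t,z)$ follows from a union bound on a polynomially fine net, because the drift is polynomially bounded. The singular Grönwall inequality proves the claim and shows that the stopping does not occur. □

**Remark 2.4.** Define the nested sets of configurations

$$\mathcal G_k(t)=\{X:\mathfrak d(t,X)\le C_2^kN^{-\eta/3}\},\qquad0\le k\le k_*:=\Big\lfloor\frac{\eta\log N}{6\log C_2}\Big\rfloor.$$

We fix $C_2$ so large that any succession of at most ten of the following operations leads from $\mathcal G_k$ to $\mathcal G_{k+1}$:

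- running the system up to any later time (w.o.p., by Lemma 2.3);
- adding, removing or moving one particle, which changes $m_X$ by $O(N^{-\eta})$;
- displacing all particles by $O(N^\eta\ell)$ and changing time by at most $\tau$, which changes $\mathfrak d$ by $O(N^{-c})$.

By Bernstein's concentration inequality, the independent initial data lie in $\mathcal G_0(0)$ w.o.p.

### 2.2 Removal of the Truncation

Equation (1.1) has a unique solution up to its first collision. If a collision occurs before $T$, we set $X_t=X_0$ for all $t$. The next lemma shows that this convention plays no role.

**Lemma 2.5.** *For suitable $C_*$ and $C_0$, the solution of (1.1) coincides on $[0,T]$ with the $N$-system driven by the same data, with probability $1-O(N^{-10})$.*

**Proof.** With probability $1-O(N^{-10})$, we have $X_0\in\mathcal G_0(0)$ and all initial distances exceed $N^{-20}$. Run the $N$-system until it ceases to be spread or some distance reaches $\lambda(t)$. Until then it solves (1.1). By Lemma 2.3, the first alternative has negligible probability. In this proof, the powers hidden in $\lesssim_*$ do not depend on $C_*$ or $C_0$.

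For $z$ in an $a/2$-net, take the cutoff $\chi$ with $L=a$ and set

$$\mathcal E_z=\frac1N\sum_{i<j}\chi_i\chi_j|x_{ij}|^{-s},\qquad\mathcal E=\max_z\mathcal E_z.$$

Initially $\mathcal E\le\Theta_0:=N^{1+20s}$. Let $1\leq\Theta\le\Theta_0$, put $\lambda_\Theta=r\Theta^{-1/s}$, and suppose that $\mathcal E\le2\Theta$. Then all distances are $\gtrsim\lambda_\Theta$. Using (2.2) and $|\chi_i-\chi_j|\lesssim|x_{ij}|/a$, we find

$$|b_i|\lesssim_*\frac\Theta{\lambda_\Theta},\qquad\nabla_i\mathcal E_z=-\chi_i^2b_i+O_*\Big(\frac\Theta a\Big),\qquad|\Delta\mathcal E_z|\lesssim_*\frac\Theta{\lambda_\Theta^2}.$$

Only $O(N^\eta)$ of the gradients are nonzero. Therefore

$$\mathcal L_t\mathcal E_z+\tfrac12|\nabla\mathcal E_z|^2\le-\tfrac12\sum_i\chi_i^2|b_i|^2+O_*\Big(\frac{\Theta^2}{\lambda_\Theta^2}\Big(\frac1\Theta+\frac ra\Big)\Big).\tag{2.5}$$

Suppose also that $\mathcal E_z\ge\Theta/4$. Then one pair contributes $\gtrsim N^{-2\eta}\Theta$ to $\mathcal E_z$. Its energy is at most $2\Theta$, so $\chi_i\chi_j\gtrsim N^{-2\eta}$ and $|x_{ij}|\lesssim_*\lambda_\Theta$. Apply (2.3) with $\bar e\lesssim_*\Theta$, together with the Cauchy-Schwarz inequality. This gives

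$$\Theta^2/\lambda_\Theta^2\lesssim_*\sum_i\chi_i^2|b_i|^2.$$

If $\Theta\ge N^{C'\eta}$ with $C'$ large, the negative term dominates in (2.5). Thus, on $\{\mathcal E\le2\Theta\}$,

$$\mathcal L_te^{\mathcal E_z/2}\le-\gamma_\Theta e^{\mathcal E_z/2}+N^Ce^{\Theta/8},\qquad\gamma_\Theta=N^{-C\eta}\Theta^2/\lambda_\Theta^2.$$

Start from $\mathcal E\le\Theta$. Itô's formula and Markov's inequality show that, w.o.p., $\mathcal E$ stays below $2\Theta$ up to time $T$, and is at most $\Theta/2$ after the time

$$\Theta/\gamma_\Theta=N^{1+C\eta}\lambda_\Theta^{s+2}.$$

Apply this with $\Theta=\Theta_0,\Theta_0/2,\dots$ until $\Theta\asymp N^{C'\eta}$. The durations increase geometrically, so during the stage of level $\Theta$ we have $t\lesssim_*N\lambda_\Theta^{s+2}$. At the last level, $r\lesssim_*\lambda_\Theta$. Choose $C_0$ with $N^{-C_0}\le N\lambda_{\Theta_0}^{s+2}$, and then $C_*$ large. All distances then stay above $2\lambda(t)$ w.o.p. □

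## 3 Kolmogorov Equations for Few Particles

In this chapter $M\lesssim N^\eta$, and $Q_t$ is the semigroup of the $M$-system after time $t_0$. A function is *symmetric* if it is invariant under permutations of the particles. Set

$$\theta=N^{\kappa/2}r^2,\qquad\varepsilon=(r/\sqrt\theta)^\sigma=N^{-\kappa\sigma/4}.$$

### 3.1 Comparison with Free Particles

**Lemma 3.1.** *For symmetric $\Phi$ and $t\le\theta$,*

$$\|Q_t\Phi-e^{t\Delta}\Phi\|_\infty\lesssim_*\varepsilon\theta\|\nabla^2\Phi\|_\infty,\qquad\|Q_\theta\Phi-e^{\theta\Delta}\Phi\|_\infty\lesssim_*\varepsilon^{1/4}\|\Phi\|_\infty.$$

**Proof.** By symmetry, $|(\nabla_i-\nabla_j)\Phi|\le2|x_{ij}|\|\nabla^2\Phi\|_\infty$. Apply Itô's formula to $e^{(t-v)\Delta}\Phi(X_v)$. Lemma 2.2(iii) with $L=\sqrt\theta$ gives the first bound.

For the second, let $\|\Phi\|_\infty\le1$, $h=\varepsilon^{1/2}\theta$ and $D=N^\eta\sqrt h$. Suppose that all distances in $X$ are at least $D$. Free particles then remain $D/2$ apart for a time $h$ w.o.p., and on such configurations the drift is $O_*(r^sD^{-s-1})$. Girsanov's theorem for the stopped drift and Pinsker's inequality yield

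$$|Q_h\Phi-e^{h\Delta}\Phi|(X)\lesssim_*(r/D)^s\le\varepsilon^{1/4}.$$

The indicator of the remaining configurations is bounded by the symmetric function

$$\Xi=\sum_{i<j}\big(1-\zeta(x_{ij}/2D)\big).$$

By the first bound,

$$Q_{\theta-h}\Xi\lesssim_*(D/\sqrt\theta)^d+\varepsilon\theta/D^2\lesssim_*\varepsilon^{1/4}.$$

Hence $Q_\theta\Phi=Q_{\theta-h}e^{h\Delta}\Phi+O_*(\varepsilon^{1/4})$. Apply the first bound once more, now to $e^{h\Delta}\Phi$. By (1.4), the error is $O_*(\varepsilon\theta/h)=O_*(\varepsilon^{1/2})$. □

### 3.2 A Smoothing Estimate

**Proposition 3.2.** *For bounded measurable symmetric $\Phi$ and $0<t\le1$,*

$$[Q_t\Phi]_\alpha\lesssim N^\kappa t^{-\alpha/2}\|\Phi\|_\infty.$$

**Proof.** Let $\|\Phi\|_\infty\le1$. For symmetric $v$, define

$$\omega(v)=\inf\{\|v_0\|_\infty+\theta\|\nabla^2v_1\|_\infty:\ v=v_0+v_1,\ v_0,v_1\text{ symmetric}\}.$$

Lemma 3.1 gives $\|(Q_\theta-e^{\theta\Delta})v\|_\infty\le\varepsilon^{1/5}\omega(v)$, since $\eta$ is small compared with $\kappa$. By (1.4), $\omega(e^{j\theta\Delta}v)\lesssim\|v\|_\infty/(j+1)$ for all integers $j\ge0$. The identity

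$$Q_{n\theta}=e^{n\theta\Delta}+\sum_{j<n}e^{(n-1-j)\theta\Delta}(Q_\theta-e^{\theta\Delta})Q_{j\theta}$$

shows that $y_n=\omega(Q_{n\theta}\Phi)$ satisfies

$$y_n\le\frac C{n+1}+C\varepsilon^{1/5}\sum_{j<n}\frac{y_j}{n-j}.$$

As $\varepsilon^{1/5}\log N\to0$, induction gives $y_n\le2C/(n+1)$ for $n\theta\le1$. Applying this to $Q_{t'}\Phi$ with $t'<\theta$, we obtain $\omega(Q_t\Phi)\lesssim\theta/t$.

Now let $h=\min(t/2,N^{-\kappa/2}r^2)$. We claim that

$$[e^{h\Delta}Q_{t-h}\Phi]_\alpha\lesssim N^\kappa t^{-\alpha/2}.\tag{3.1}$$

For $t\le2\theta$ this follows from (1.4). For $t>2\theta$, write $Q_{t-h}\Phi=v_0+v_1$ with $\|v_0\|_\infty\lesssim\theta/t$, $\|v_1\|_\infty\lesssim1$ and $\|\nabla^2v_1\|_\infty\lesssim1/t$. Then use (1.4) for $v_0$ and interpolation for $v_1$.

For symmetric $v$, the drift term in the generator is at most

$$C[v]_\alpha\sum_{i<j}|F_{t_0}(x_{ij})||x_{ij}|^{\alpha-1}\lesssim_*r^{\alpha-2}[v]_\alpha.$$

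The quantity $\mathcal S=\sup_{t\le1}t^{\alpha/2}[Q_t\Phi]_\alpha$ is finite because the drift is smooth. Duhamel's formula on $[t-h,t]$ and (3.1) give

$$\mathcal S\lesssim N^\kappa+N^{C\eta-\kappa(2-\alpha)/4}\mathcal S.$$

The last term can be absorbed. □

## 4 Weak-Error Estimation

Until the proof of Theorem 4.5, all systems are truncated. Fix $\bar t\le T$ and $\|\varphi\|_{C^3}\le1$. Define $u$ as in Section 1.3 for the $N$-system, and put

$$w(t,X)=u(t,X)-\sum_i\varphi_t(x_i).$$

This symmetric function solves

$$\partial_tw+\mathcal L_tw+R=0,\qquad w(\bar t,\cdot)=0,\tag{4.1}$$

where, for a configuration of any size,

$$R(t,X)=-\sum_i\mathcal K_t\varphi_t(x_i)+\sum_{i<j}F_t(x_{ij})\cdot(\nabla\varphi_t(x_i)-\nabla\varphi_t(x_j)).$$

By Lemma A.2, $u$ and $w$ are polynomially bounded in $C^2$. Events of negligible probability therefore make negligible contributions to the formulas below.

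### 4.1 Regularity of the Solution to the Kolmogorov Equation

For $t\in[t_0,\bar t]$, define

$$A_k(t)=\sup_Y\,[w(t,\cdot,Y)]_{\alpha,\ell},\qquad B_k(t)=\sup_Y\,[w(t,\cdot,Y)]_\alpha,$$

where $Y$ ranges over the $(N-1)$-particle configurations in $\mathcal G_k(t)$. Lemma A.1 and symmetry imply, for $X\in\mathcal G_k(t)$,

$$\begin{aligned}|\nabla_iw|&\lesssim A_{k+1}+\ell^{\alpha-1}B_{k+1},\\ |(\nabla_i-\nabla_j)w|&\lesssim A_{k+1}|x_{ij}|^{\alpha-1}+B_{k+1}(|x_{ij}|\wedge\ell)^{\alpha-1}.\end{aligned}\tag{4.2}$$

Let $\Lambda=\sqrt{\log N}$ and $\bar A_k=\sup_te^{-\Lambda(\bar t-t)}A_k(t)$, and define $\bar B_k$ in the same way.

**Lemma 4.1.** *For $k\le k_*-2$,*

$$\bar A_k\lesssim N^{-\eta/6}+\Lambda^{\alpha/2-1}\bar A_{k+2}+N^{-c}\bar B_{k+2}.$$

**Proof.** We decouple the first particle. Let $Y_v$ be the $(N-1)$-system started at time $t$ from $Y\in\mathcal G_k(t)$. By (4.1),

$$w(t,x,Y)=\mathbf E\int_t^{\bar t}\Big[R(v,Y_v)+\big(e^{(v-t)\Delta}S(v,\cdot,Y_v)\big)(x)\Big]dv,\tag{4.3}$$

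with

$$S(v,x,Y)=\sum_lF_v(x-y_l)\cdot(\nabla_x-\nabla_{y_l})w+R(v,x,Y)-R(v,Y).$$

The first term in (4.3) does not depend on $x$. W.o.p., $(x,Y_v)\in\mathcal G_{k+1}(v)$ for all $x$ and $v$. For $b\in\{0,\beta\}$, put

$$V_b(x)=\frac{\ell^b}N\sum_l(|x-y_l|+\lambda(t_0))^{-(s+2-\alpha+b)}.$$

By (4.2), the first sum in $S$ is $O(A_{k+2}V_0+B_{k+2}V_\beta)$. The rest of $S$ equals

$$\int NF_v(x-y)\cdot(\nabla\varphi_v(x)-\nabla\varphi_v(y))\,\mu_Y(dy)-\mathcal K_v\varphi_v(x).$$

Split the force at $L_0$, as in Lemma 2.3. The short-range parts are $O(L_0^{2-\alpha}V_0+L_0^{d-s})$. In the long-range part, replacing $\mu_Y$ by $m_Y$ costs $O(a/L_0)$, and replacing $m_Y$ by $\rho_v$ costs $O(N^{-\eta/6})$. Thus

$$|S|\lesssim N^{-\eta/6}+(A_{k+2}+N^{-c})V_0+B_{k+2}V_\beta.\tag{4.4}$$

For $0<q<d$ we have $e^{\theta\Delta/2}(|\cdot|+\lambda)^{-q}\lesssim(|\cdot|+\lambda+\sqrt\theta)^{-q}$, uniformly in $\theta\le T$. Combining this with (2.2) and $N^{-1}\lambda(t_0)^{\beta-s}\lesssim_*r^\beta$ gives

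$$\|e^{\theta\Delta/2}V_b\|_\infty\lesssim\ell^b+N^{C\eta}r^\beta\ell^b\,\theta^{-1+(\alpha-b-\beta)/2}.$$

Since $2\beta<\alpha$,

$$\int_0^\infty(\theta+\ell^2)^{-\alpha/2}\,r^\beta\ell^b\,\theta^{-1+(\alpha-b-\beta)/2}\,d\theta\lesssim(r/\ell)^\beta.$$

By (1.4), $[e^{\theta\Delta}S]_{\alpha,\ell}\lesssim(\theta+\ell^2)^{-\alpha/2}\|e^{\theta\Delta/2}S\|_\infty$. Insert (4.4) and integrate in (4.3). The only term without a polynomially small factor is

$$\bar A_{k+2}\int_0^\infty\theta^{-\alpha/2}e^{-\Lambda\theta}d\theta\lesssim\Lambda^{\alpha/2-1}\bar A_{k+2}.\qquad\square$$

**Lemma 4.2.** *For $k\le k_*-2$,*

$$\bar B_k\lesssim N^{-c}+N^{3\kappa}\bar A_{k+2}+N^{-c}\bar B_{k+2}.$$

**Proof.** Fix $t$, $Y\in\mathcal G_k(t)$ and $x$, and consider the second difference of $w(t,\cdot,Y)$ at $x$ with step $h$. For $|h|\ge\ell/10$, it is $O(A_k|h|^\alpha)$. For $|h|\le N^{-C}$ with $C$ large, it is at most $N^{-1}|h|^\alpha$ by Lemma A.2. In the remaining range, negligible errors stay negligible after division by $|h|^\alpha$.

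We now decouple the whole cluster $I$ of the first particle in $(x,Y)$. Let $U$ be the $\ell/5$-neighborhood of its points. Evolve $I$ and $I^c$ as independent systems, and call the second one $Y'$. By Lemma 2.1, w.o.p. the particles of $I$ stay in $U$ and $Y'$ stays at distance at least $\ell/2$ from $U$ for a time $\tau$. This holds for all three starting points $x,x\pm h$. By Remark 2.4, the configurations in $U^I\times\{Y'_v\}$ belong to $\mathcal G_{k+1}(v)$.

With $t'=(t+\tau)\wedge\bar t$, equation (4.1) gives

$$w(t,X)=\mathbf E\big[Q_{t'-t}w(t',\cdot,Y'_{t'})\big](X_I)+\mathbf E\int_t^{t'}\Big[R(v,Y'_v)+\big(Q_{v-t}S_I(v,\cdot,Y'_v)\big)(X_I)\Big]dv,$$

where

$$S_I(v,X)=\sum_{j\in I,\,l\notin I}F_v(x_{jl})\cdot(\nabla_j-\nabla_l)w+R(v,X)-R(v,X_{I^c}).$$

At negligible cost, we multiply the functions on which $Q$ acts by the indicator of $U^I$. They remain symmetric in the variables of $I$.

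*The source.* By (4.2) and (2.2), on $U^I$,

$$|S_I|\lesssim_*1+B_{k+2}(v)\,(1+N^{-1}\ell^{\alpha-2-s}).$$

By Proposition 3.2, its contribution to $\bar B_k$ is at most

$$N^{\kappa+C\eta}\Big(\ell^{2-\alpha}+\big(\ell^{2-\alpha}+(r/\ell)^s\big)\bar B_{k+2}\Big)\lesssim N^{-c}(1+\bar B_{k+2}).$$

*The terminal term.* It vanishes if $t'=\bar t$. Otherwise $t'-t=\tau$, and we set $\Phi=w(t',\cdot,Y'_{t'})$. The set $U$ lies in a ball of radius $O(N^\eta\ell)$ around $x$, and moving the particles of $I$ within this ball keeps the configuration in $\mathcal G_{k+1}$. By Lemma A.1, the mixed second differences of $\Phi$ in any two variables are $O_*(A_{k+2}\ell^\alpha)$ there. Telescoping twice and using symmetry,

$$\Phi((z_j)_{j\in I})-\Phi(x,\dots,x)=\sum_{j\in I}\big[\Phi(z_j,x,\dots,x)-\Phi(x,\dots,x)\big]+O_*(A_{k+2}\ell^\alpha).$$

By Lemma A.1 again, the bracket equals $q\cdot(z_j-x)+O_*(A_{k+2}\ell^\alpha)$, with one polynomially bounded vector $q$ for all $j$.

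The force is odd, so the sum of the lifted positions of the cluster is a martingale. The constant and linear parts of $\Phi$ therefore contribute an affine function of the starting point, up to a negligible error. Its second difference vanishes. By Proposition 3.2, the remainder contributes at most

$$N^{\kappa+C\eta}\tau^{-\alpha/2}\ell^\alpha\bar A_{k+2}\lesssim N^{3\kappa}\bar A_{k+2}.\qquad\square$$

**Corollary 4.3.** *For $t\in[t_0,\bar t]$, $k\le k_*/2$ and $X\in\mathcal G_k(t)$,*

$$\max_i|\nabla_iu(t,X)-\nabla\varphi_t(x_i)|\lesssim N^{-\eta/7}.$$

**Proof.** Put $D_k=\bar A_k+N^{-4\kappa}\bar B_k$. The two lemmas give

$$D_k\le CN^{-\eta/6}+C\Lambda^{\alpha/2-1}D_{k+2}.$$

Every $D_k$ is polynomially bounded. For $k\le3k_*/4$ we can iterate a number of times proportional to $\log N$. Since $\Lambda\to\infty$, the remainder is then negligible, and $D_k\lesssim N^{-\eta/6}$. The claim follows from (4.2) and $e^{\Lambda T}=N^{o(1)}$. □

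### 4.2 The Initial Layer

Independent initial data may contain pairs much closer than $r$. The interval $[0,t_1]$, where $t_1=t_0\wedge\bar t$, therefore needs a separate argument.

**Lemma 4.4.** *Let $t\le t_1$ and $(x,Y)\in\mathcal G_k(t)$ with $k\le k_*/4$. For every $x'$,*

$$|w(t,x,Y)-w(t,x',Y)|\lesssim N^{-\eta/7}|x-x'|+N^{-c}.\tag{4.5}$$

*Moreover, for the $N$-system started in $\mathcal G_0(0)$, every $i$ and every $p<\infty$,*

$$\Big\|\int_0^{t_1}|\nabla_iw(t,X_t)|^2dt\Big\|_{L^p}\lesssim N^{-c}.\tag{4.6}$$

**Proof.** Let $\Gamma_k$ be the supremum of $|\nabla_iu(t,X)|/f(t)$ over $i$, $t\le t_1$ and $X\in\mathcal G_k(t)$. Let $\Omega_k$ be the corresponding supremum of $|u(t,x,Y)-u(t,x',Y)|$. At time $t_1$ we have $|\nabla_iw|\lesssim N^{-\eta/7}$ on the sets used below. This follows from Corollary 4.3, or from $w=0$ if $t_1=\bar t$.

*Step 1.* Decouple one particle as in (4.3), now for $u$ and over the time

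$$h=\min\big(t_1-t,\ N^{-2\kappa}f(t)^{-2}\big).$$

The terminal term has gradient $O(1+N^\kappa f(t)\Omega_{k+1})$. Since $f$ is nonincreasing and $\sum_l|F_t(x-y_l)|\lesssim_*f(t)$, the source term has gradient $O_*(\sqrt h\,f(t)^2\Gamma_{k+1})$. Hence

$$\Gamma_k\lesssim1+N^\kappa\Omega_{k+1}+N^{-\kappa/2}\Gamma_{k+1}.\tag{4.7}$$

*Step 2.* Let $I$ consist of the first particle and the particles of $Y$ joined to $x$ or $x'$ by steps of length at most $\ell$. Decouple $I$ from $I^c$ on $[t,t_1]$, for both initial configurations, using the same evolution of $I^c$.

Lemma 2.1 applies because $t_0\le\tau$. The total size of the omitted forces is $O_*(1/\ell)$, so by (2.1) the decoupling changes $u$ by $O_*(\Gamma_{k+1}r/\ell)$. Each particle of $I$ moves by $O(N^\eta\ell)$. Comparing the terminal configurations one particle at a time gives

$$\big|u(t,x,Y)-u(t,x',Y)-\varphi_{t_1}(x)+\varphi_{t_1}(x')\big|\lesssim N^{-\eta/7}|x-x'|+N^{-c}(1+\Gamma_{k+1}).\tag{4.8}$$

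In particular, $\Omega_k\lesssim1+N^{-c}\Gamma_{k+1}$. With (4.7), this yields $\Gamma_k\lesssim N^\kappa+N^{-\kappa/2}\Gamma_{k+2}$. A bounded number of iterations gives $\Gamma_k\lesssim N^\kappa$ for $k\le k_*/3$. Now (4.5) follows from (4.8), since $\varphi_t-\varphi_{t_1}=O(t_0)$.

*Step 3.* Let $I$ be the initial cluster of particle $i$. Let $X'$ be an independent $|I|$-system with the same initial positions. Consider

$$H_t=u(t,X_t)-u(t,X'_t,X_t^{I^c}),$$

stopped when the conclusion of Lemma 2.1 fails for $X$ or $X'$. Applying (4.5) successively to the particles of $I$ gives $|H_t|\lesssim N^{-c}$.

The first term of $H$ is a martingale. The drift of the second comes only from forces between $I^c$ and the two copies of $I$. It is thus $O_*(N^\kappa f(t)/\ell)$, and its time integral is $O(N^{-c})$. The martingale part of $H$ is therefore bounded by $O(N^{-c})$.

The Brownian motion $W^i$ drives only the first term of $H$. Hence the bracket of $H$ dominates $\int|\nabla_iu(t,X_t)|^2dt$. The Burkholder-Davis-Gundy inequality and $|\nabla\varphi_t|\lesssim1$ give (4.6). □

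### 4.3 Proof of the Main Theorem

**Theorem 4.5.** *Let $d\ge1$ and let Assumption 1.1 hold. There is $\delta=\delta(d,s)>0$ such that the fluctuation field of the untruncated system (1.1) has the following properties.*

*(i) For $t^1,\dots,t^n\in[0,T]$, $\varphi^1,\dots,\varphi^n\in C^3(\mathbb T^d)$ and $\mathcal F\in C_b^3(\mathbb R^n)$,*

$$\Big|\mathbf E\mathcal F\big((Z^N_{t^j}(\varphi^j))_{j\le n}\big)-\mathbf E\mathcal F\big((Z_{t^j}(\varphi^j))_{j\le n}\big)\Big|\lesssim N^{-\delta}.$$

*The covariances converge at the same rate.*

*(ii) For every $k>d/2+5$, the process $Z^N$ converges in law to the solution $Z$ of (1.3) in $C([0,T],H^{-k}(\mathbb T^d))$.*

**Proof.** Since $|Z^N_t(\varphi)|\le2\sqrt N\|\varphi\|_\infty$, Lemma 2.5 reduces all assertions to the truncated system. Set $\delta=\eta/7$ and

$$\tilde Z^N_{\bar t}(\varphi)=\frac1{\sqrt N}\sum_i\Big(\varphi_0(X^i_0)-\int\varphi_0\rho_0+\sqrt2\int_0^{\bar t}\nabla\varphi_t(X^i_t)\cdot dW^i_t\Big).$$

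For $\|\varphi\|_{C^3}\le1$, formula (1.7) gives

$$\sqrt N\,(Z^N_{\bar t}-\tilde Z^N_{\bar t})(\varphi)=w(0,X_0)-\mathbf Ew(0,X_0)+\sqrt2\sum_i\int_0^{\bar t}\nabla_iw\cdot dW^i_t.$$

By (4.5), resampling one initial position changes $w(0,X_0)$ by $O(N^{-\delta})$ in every $L^p$. Apply Burkholder's inequality to the martingale that reveals the initial positions one at a time. The initial term is then $O(N^{1/2-\delta})$ in $L^p$.

The stochastic integral obeys the same bound. On $[0,t_1]$ this follows from (4.6), and afterwards from Corollary 4.3 and Lemma 2.3. Thus, for all $p<\infty$,

$$\sup_{t\le T}\|Z^N_t(\varphi)-\tilde Z^N_t(\varphi)\|_{L^p}\lesssim N^{-\delta}\|\varphi\|_{C^3}.\tag{4.9}$$

For (i), write $(\tilde Z^N_{t^j}(\varphi^j))_j=\mathcal M_T$. Here $\mathcal M$ is a continuous martingale, and $\mathcal M_0$ is a normalized sum of bounded, centered, independent and identically distributed vectors. The bracket of $\mathcal M$ has density

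$$2\,\mathbf 1_{t\le t^j\wedge t^{j'}}\int\nabla\varphi^j_t\cdot\nabla\varphi^{j'}_t\,d\mu^N_t.$$

By Lemma 2.3, this is w.o.p. within $O(N^{-\eta/3})$ of the matrix $\Sigma_t$ obtained by replacing $\mu^N_t$ with $\rho_t$.

Let $v$ solve $\partial_tv+\frac12\Sigma_t:\nabla^2v=0$ with $v(T,\cdot)=\mathcal F$. It is a Gaussian average of $\mathcal F$, and hence bounded in $C^3$. Itô's formula yields

$$\mathbf E\mathcal F(\mathcal M_T)=\mathbf Ev(0,\mathcal M_0)+O(N^{-\eta/3}).$$

By Lindeberg's argument, replacing $\mathcal M_0$ with a Gaussian vector of the same covariance costs $O(N^{-1/2})$. Together with (1.6) and (4.9), this proves the weak-error bound. The covariance statement follows from (4.9) with $p=2$ and Itô's isometry.

For (ii), Lemma A.2 and Burkholder's inequality give

$$\|\tilde Z^N_t(\varphi)-\tilde Z^N_{t'}(\varphi)\|_{L^p}\lesssim|t-t'|^{1/2}\|\varphi\|_{C^5}.$$

The truncated drift is polynomially bounded. Using this and (4.9),

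$$\|Z^N_t(\varphi)-Z^N_{t'}(\varphi)\|_{L^p}\lesssim\min\big(N^C|t-t'|^{1/2},\ |t-t'|^{1/2}+N^{-\delta}\big)\|\varphi\|_{C^5}.$$

The minimum is $O(|t-t'|^{\delta'})$ for some $\delta'>0$ that does not depend on $p$ or $N$. Sum over the Fourier basis in $H^{-k'}$, where $d/2+5<k'<k$, and take $p>1/\delta'$. The initial values are bounded in $L^2(\Omega;H^{-k'})$. Kolmogorov's criterion and the compact embedding $H^{-k'}\subset H^{-k}$ give tightness, and (i) identifies the limit. □

**Remark 4.6.** The exponent $\delta$ is small, and we do not claim that it is optimal. Whenever $\sup_{t\le T}\|\mathbf E\mu^N_t-\rho_t\|_{H^{-k}}=o(N^{-1/2})$, part (ii) also holds with the centering $\rho_t$.

## A Analytic Setup

**Lemma A.1.** *Suppose that a function $v$ on $\mathbb T^d\times\mathbb T^d$ has seminorms $[\cdot]_{\alpha,\ell}\le A$ and $[\cdot]_\alpha\le B$ in each of its two variables, uniformly in the other. Then $v=v_1+v_2$, where, jointly in both variables,*

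$$\|\nabla v_1\|_\infty+[v_1]_\alpha\lesssim A,\qquad\|v_2\|_\infty\lesssim A\ell^\alpha,\qquad\|\nabla v_2\|_\infty\lesssim B\ell^{\alpha-1},\qquad[v_2]_\alpha\lesssim B.$$

**Proof.** Take an even Schwartz kernel of integral one with compactly supported Fourier transform. Let $v^L$ be the convolution of $v$ with this kernel at scale $L$ in both variables. Smoothing one variable at a time and using evenness,

$$\|v-v^L\|_\infty\lesssim\min\big(A(L+\ell)^\alpha,\ BL^\alpha\big).$$

The function $v^L-v^{2L}$ has frequencies $O(1/L)$. By Bernstein's inequality, its derivatives of order $j$ obey the same bound multiplied by $L^{-j}$. Take $v_1=v^\ell$, and sum over the dyadic scales above and below $\ell$ respectively. The sums converge because $1<\alpha<2$ and $v^L$ is constant for large $L$. □

**Lemma A.2.** *Equation (1.5) has a unique solution, and $\|\varphi_t\|_{C^{j+\alpha}}\lesssim\|\varphi\|_{C^{j+\alpha}}$ for integers $j\geq0$. As an element of $C^1$, this solution is Lipschitz in $\bar t$ with constant $O(\|\varphi\|_{C^5})$. If $\|\varphi\|_{C^3}\le1$, the functions $u$ and $w$ of Chapter 4 are bounded in $C^2$ by a power of $N$.*

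**Proof.** Substitute $y=x-h$ in $\mathcal K_t$. Since $|h|^{\alpha-2-s}$ is integrable and $\rho$ is smooth, $\mathcal K_t$ is bounded from $C^{j+\alpha}$ to $C^j$. The heat semigroup maps $C^j$ back to $C^{j+\alpha}$ with integrable norm $O(t^{-\alpha/2})$. Picard iteration gives existence, uniqueness and the bound.

The equation implies $\|\varphi_t-\varphi\|_{C^2}\lesssim(\bar t-t)\|\varphi\|_{C^5}$. The flow property then gives the Lipschitz dependence on $\bar t$.

Finally, $|u|\le N$. The truncated drift, its first derivatives, and the first two derivatives of the terminal datum are polynomially bounded. Apply Duhamel's formula with the free heat semigroup on intervals of length at most $N^{-C}$. For large $C$ the drift term can be absorbed, which bounds first $\nabla u$ and then $\nabla^2u$ by powers of $N$. □
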